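\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\makeatletter
\renewcommand\paragraph{\@startsection{paragraph}{4}{\z@}%
  {1.25ex \@plus1ex \@minus.2ex}{-1em}{\normalfont\normalsize\bfseries}}
\makeatother

\newcommand*\Z{\mathbf Z}
\newcommand*\Q{\mathbf Q}
\newcommand*\R{\mathbf R}
\newcommand*\C{\mathbf C}
\newcommand*\T{\mathbf T}
\newcommand*\cB{\mathcal B}
\newcommand*\cC{\mathcal C}
\newcommand*\cH{\mathcal H}
\newcommand*\cK{\mathcal K}
\newcommand*\cM{\mathcal M}
\newcommand*\cN{\mathcal N}
\newcommand*\cR{\mathcal R}
\newcommand*\cV{\mathcal V}
\newcommand*\cW{\mathcal W}
\newcommand*\cX{\mathcal X}
\newcommand*\hG{\widehat\Gamma}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\Sp{Sp}

\newtheorem{Theorem}{Theorem}
\newtheorem{ExternalTheorem}{Theorem}
\renewcommand\theExternalTheorem{\Alph{ExternalTheorem}}
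\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}

\begin{document}

\title{Noncongruence Veech groups in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the congruence problem for Veech groups of square-tiled
surfaces in every genus, up to torus covers of bounded degree. In a
fixed genus, the index of the Veech group in its congruence closure
tends to infinity if and only if the degree does. In particular, each
minimal stratum contains only finitely many primitive square-tiled
surfaces whose Veech group is a congruence subgroup.
\end{abstract}

\maketitle

{\small Keywords: congruence problem, Veech group, square-tiled
surfaces, Hecke correspondences}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

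A translation surface $X$ of genus $g\geqslant2$, given by a
holomorphic $1$-form $\omega$, is \textbf{square-tiled} if the relative
periods of $\omega$ lie in a lattice. After applying an element of
$\GL^+(2,\R)$ we may, and always will, assume that the absolute periods
form the lattice $\Z^2$. Integrating $\omega$ then gives a covering of
$\T^2=\R^2/\Z^2$, branched over torsion points, which factors through no
larger torus. We call its degree $d(X)$ the \textbf{degree} of $X$. It
is the area of $X$. When all the zeros of $\omega$ lie over one point,
as they do in the minimal stratum $\cH(2g-2)$, it is the number of
squares in the primitive tiling.

The stabiliser $\Gamma$ of $X$ in $\SL(2,\R)$ is its \textbf{Veech
group}. It has finite index in $\SL(2,\Z)$ \cite{GJ}, and it uniformises
a Teichm\"uller curve in the moduli space $\cM_g$. The congruence
problem asks when $\Gamma$ is a congruence subgroup, so that this curve
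is a modular curve. Let $\hG$ be the smallest congruence subgroup
containing $\Gamma$. Borrowing a word from \cite{WS}, we call
\[
\delta(X)=[\hG:\Gamma]
\]
the \textbf{deficiency} of $X$. It equals $1$ exactly when $\Gamma$ is a
congruence subgroup.

\paragraph{Earlier results on the congruence problem.}
Schmith\"usen \cite{Sch1} found a noncongruence Veech group in $\cH(2)$,
using an idea of K\"uhnlein. Hubert and Leli\`evre \cite{HL} then
treated this whole stratum. They relied on the classification of its
$\SL(2,\Z)$-orbits, completed by McMullen \cite{Mc}, and on a formula
for the sizes of the orbits, later proved by Leli\`evre and Royer
\cite{LR}.

\begin{ExternalTheorem}[Hubert--Leli\`evre]
A square-tiled surface in $\cH(2)$ has a congruence Veech group if and
only if its degree is $3$.
\end{ExternalTheorem}

Weitze-Schmith\"usen \cite{WS} showed that in $\cH(2)$ the group $\hG$
has index $1$ or $3$ in $\SL(2,\Z)$. In other strata, the results we
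know of concern particular families. For instance, Schlage-Puchta and
Weitze-Schmith\"usen \cite{SW} construct in every stratum infinitely
many surfaces with $\hG=\SL(2,\Z)$ and $\Gamma\neq\hG$.

If the genus is allowed to grow, congruence Veech groups are
plentiful. Most congruence subgroups of prime level are Veech groups
\cite{Sch2}, and so is every finite-index subgroup of $\Gamma(2)$
containing $-I$ \cite{ElMc}.

\paragraph{Statement of results.}
We treat all square-tiled surfaces of a given genus at once.

\begin{Theorem}\label{thm:main}
Let $(X_i)$ be a sequence of square-tiled surfaces of a fixed genus
$g\geqslant2$. Then $\delta(X_i)\to\infty$ if and only if
$d(X_i)\to\infty$.
\end{Theorem}

There is no hypothesis on the stratum, on the monodromy group of the
covering, or on the invariant subvarieties containing the surfaces.

\begin{Corollary}\label{cor:bounded}
For each $g$ there is a constant $C(g)$ such that every square-tiled
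surface of genus $g$ and degree greater than $C(g)$ has a noncongruence
Veech group.
\end{Corollary}

\begin{Corollary}
For each $g\geqslant2$, only finitely many of the Teichm\"uller curves
generated by square-tiled surfaces in $\cH(2g-2)$ are uniformised by
congruence subgroups. The same holds in any stratum for the surfaces
whose zeros all lie over one point of $\T^2$.
\end{Corollary}

Indeed, a once-punctured torus has finitely many covers of each degree.

\begin{Remark}
Without the condition on the zeros, finiteness fails. A double cover of
$\T^2$ branched over $0$ and over a point $b$ of order $n$ lies in
$\cH(1,1)$. It is determined by a point $b'$ with $2b'=b$, so its Veech
group contains $\Gamma(2n)$. In general, Corollary~\ref{cor:bounded}
confines the congruence examples to finitely many Hurwitz spaces of
torus covers. We do not decide which surfaces in these spaces are
examples, and our proof gives no value for $C(g)$.
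\end{Remark}

\paragraph{Link with Hecke operators.}
The proof in \cite{HL} compares the index of $\Gamma$ with its cusp
widths. We need to know neither. We use instead that a congruence
subgroup has Hecke correspondences of small degree, a feature whose
absence for noncongruence subgroups is well known \cite{Be}. These
correspondences produce matrices $h\in\SL(2,\Q)$ such that a definite
proportion of the cylinders of $X$ have the same holonomy as a cylinder
of $hX$. We show that in large degree this forces an isogeny of bounded
degree between factors of the two Jacobians, and that there are too many
such $h$ for this to be possible.

As in the finiteness theorems of Matheus--Wright \cite{MW} and
Eskin--Filip--Wright \cite{EFW}, we pass to a limit of Teichm\"uller
curves. The isogeny we find is a measurable analogue of the one that
Chen and Wright \cite{CW} attach to an invariant subvariety of a product
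of strata. We do not need any classification of invariant measures on
such products.

\section{Background}

Throughout, $G=\SL(2,\R)$. When a surface is viewed as a point $x$ of a
stratum, it is rescaled to have area one. We write
$z_x:H_1(x;\R)\to\R^2$ for its period map, and $P_x\subset H_1(x;\R)$
for the plane Poincar\'e dual to the span of
$\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. The kernel of
$z_x$ is the symplectic complement of $P_x$. From now on the letter $g$
denotes an element of $G$, except in Lemma~\ref{lem:easy}. Homology is
transported along $G$-orbits by the flat connection, so that
$z_{gx}=gz_x$.

\subsection{Congruence subgroups}

Let $\Gamma(N)$ be the principal congruence subgroup of level $N$. Since
$\hG\subset\Gamma\,\Gamma(N)$, we have
$\delta(X)\leqslant[\Gamma(N):\Gamma\cap\Gamma(N)]$ for every $N$. This
gives one direction of Theorem~\ref{thm:main}.

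\begin{Lemma}\label{lem:easy}
If $X$ has genus $g$ and degree $d$, then
$\delta(X)\leqslant(d!)^{2g-1}$.
\end{Lemma}

\begin{proof}
The branch locus $B\subset\T^2$ consists of at most $2g-2$ torsion
points, so some $\Gamma(N)$ fixes it pointwise. This group permutes the
covers of degree $d$ of $\T^2\setminus B$. The fundamental group of
$\T^2\setminus B$ is free of rank at most $2g-1$, so there are at most
$(d!)^{2g-1}$ such covers.
\end{proof}

We use Selberg's eigenvalue bound \cite{Se} in the following form.

\begin{ExternalTheorem}[Selberg]\label{thm:selberg}
There are a compactly supported probability measure $\mu$ on $G$ and a
number $\theta<1$ such that $\|\mu*f\|_2\leqslant\theta\|f\|_2$ for
every $N$ and every $f\in L^2(G/\Gamma(N))$ of mean zero.
\end{ExternalTheorem}

\subsection{Invariant submanifolds}

\begin{ExternalTheorem}[\cite{EM,EMM}]\label{thm:emm}
Let $X_i$ be surfaces with closed $G$-orbits in one stratum, and let
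$\nu_i$ be the invariant probability measures on these orbits. After
passing to a subsequence, there is an affine invariant submanifold $\cN$
containing all the $X_i$ such that $\nu_i$ converges weakly to the
affine probability measure $\nu$ of $\cN$. This measure is ergodic.
\end{ExternalTheorem}

For $x\in\cN$, project the real tangent space of the cone over $\cN$ to
absolute cohomology, and let $E_x\subset H_1(x;\R)$ be the Poincar\'e
dual of the image. It contains $P_x$. Its dimension is $2r$, where $r$
is the \textbf{rank} of $\cN$. Let $E^0_x=E_x\cap\ker z_x$.

\begin{ExternalTheorem}\label{thm:structure}
Suppose that $\cN$ contains a square-tiled surface.
\begin{enumerate}
\item The bundle $E$ is flat, symplectic, defined over $\Q$, and is a
sub-variation of Hodge structure \cite{AEM,Wr,Fi1}.
\item The monodromy group of $E$ is Zariski dense in $\Sp(E)$, and no
Lyapunov exponent of $E$ for $\nu$ is zero \cite{Fi2}.
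\item The algebraic hull of the action of $G$ on $E$, for the measure
$\nu$, is $L=\SL(P)\times\Sp(E^0)$ \cite{EFW}.
\end{enumerate}
\end{ExternalTheorem}

The points where $\cN$ crosses itself, or where a translation of the
surface acts nontrivially on $E$, form a closed invariant null set. In
the situation of Theorem~\ref{thm:emm} it contains only finitely many of
the $X_i$. We remove it from $\cN$.

\paragraph{Notation.}
Let $\pi:H_1(x;\R)\to E_x$ be the projection along the symplectic
complement of $E_x$, and put $\Lambda_x=\pi(H_1(x;\Z))$. This is a flat
lattice in $E_x$. We have $z_x\circ\pi=z_x$, and
$m_0\Lambda_x\subset H_1(x;\Z)$ for an integer $m_0$ depending only on
$\cN$.

\medskip

In the rest of this section, $\cN$ contains a square-tiled surface and
has rank $r\geqslant2$. The restriction of $z_x$ to $E_x$ is part of a
system of local coordinates on the cone over $\cN$. Since proper
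algebraic conditions define null sets, almost every $x$ has the
following properties:
\begin{equation}\label{eq:generic}
\begin{minipage}{0.82\textwidth}
linearly independent vectors of $\Lambda_x$ have linearly independent
periods, and neither $P_x$ nor $E^0_x$ is defined over $\overline\Q$.
\end{minipage}
\end{equation}
In particular $z_x$ is injective on $\Lambda_x$.

An \textbf{extension} of $\cN$ is a standard probability space with a
measure-preserving action of $G$ and an equivariant map to $\cN$ which
carries the measure to $\nu$. As $\nu$ is ergodic, an invariant subset
of positive measure of an extension is again an extension, once its
measure is normalised. All fields below are measurable.

\begin{Lemma}\label{lem:fields}
Over an extension of $\cN$, an equivariant field of subspaces of $E$, or
of $\bigwedge^2E^*$, is almost everywhere invariant under $L$.
\end{Lemma}

\begin{proof}
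Push the measure forward to the bundle of Grassmannians and disintegrate
it over $\cN$. This gives an equivariant field of probability measures
on the fibres. The action of $L$ on probability measures on a projective
variety has locally closed orbits and real algebraic stabilisers
\cite[\S3.2]{Zi}. By the cocycle reduction lemma \cite[\S5.2]{Zi}, the
cocycle is cohomologous to one with values in such a stabiliser. By
Theorem~\ref{thm:structure}(3) this stabiliser is $L$. As $L$ is
generated by unipotent one-parameter subgroups, an $L$-invariant
probability measure on a projective space is carried by fixed points.
\end{proof}

Let $\cK$ be the closure of the monodromy group in
$\GL(\Lambda\otimes\widehat\Z)$. By Theorem~\ref{thm:structure}(2) and
strong approximation \cite{We,No}, it is open in the symplectic group of
$\Lambda\otimes\widehat\Z$. Hence it has finitely many orbits on the
primitive vectors of $\Lambda\otimes\widehat\Z$, all of them open. For
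every large prime $p$, it is transitive on the primitive vectors of
$\Lambda/p^2\Lambda$.

\begin{Lemma}\label{lem:covers}
Let $\Sigma$ be a finite set with a continuous action of $\cK$. Over an
extension of $\cN$, let $\sigma$ be an equivariant section of the
associated flat bundle. Then the conditional law of $\sigma$ given
$x\in\cN$ is almost surely $\cK$-invariant.
\end{Lemma}

\begin{proof}
The flat bundle is a finite cover of $\cN$, and the law of $(x,\sigma)$
has a $G$-invariant density with respect to the lift of $\nu$. This lift
is ergodic on each connected component, by the usual Hopf argument: the
affine stable and unstable foliations, with their product structure and
their contraction along recurrent orbits \cite[\S4]{AG}, lift to the
cover. So the density is constant on components, and these correspond to
the orbits of $\cK$.
\end{proof}

\subsection{Cylinders and the Hodge norm}

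The \textbf{Hodge norm} $\|v\|_x$ of a homology class is the $L^2$ norm
of its harmonic Poincar\'e dual. The projection $\pi$ is orthogonal for
this norm. If $c$ is the core of a cylinder of area $\alpha$, then $c$
is dual to the differential of the normalised height function of the
cylinder. Computing the energy of this form gives
\begin{equation}\label{eq:core}
\|\pi c\|_x\leqslant|z_x(c)|/\sqrt\alpha .
\end{equation}

Every translation surface has a cylinder \cite{Ma}. Fix $a>0$ such that
the surfaces having a cylinder of area greater than $a$ form a set of
positive $\nu$-measure. Let $\cV_x$ be the set of primitive vectors
$v\in\Lambda_x$ such that
\[
\|v\|_{gx}\leqslant|g\,z_x(v)|/\sqrt a\qquad\text{for all }g\in G .
\]
This is an equivariant field of sets. Apart from the word ``primitive'',
its definition involves only the Hodge norm and the periods.

\begin{Lemma}\label{lem:sv}
Over an extension of $\cN$, let $\cW\subset\cV$ be an equivariant field
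of subsets. There is a finite constant $c(\cW)$ such that, for all
$T>0$, the expected number of $v\in\cW$ with $|z_x(v)|\leqslant T$ is
$c(\cW)T^2$. Moreover $c(\cV)>0$.
\end{Lemma}

\begin{proof}
Let $v\in\cV_x$, and rotate so that $z_x(v)$ is horizontal. Take
$g=\operatorname{diag}(e^{-t},e^t)$. On $gx$, the harmonic dual of
$m_0v$ defines a map to the circle. By the coarea formula and the
Cauchy--Schwarz inequality, one of its regular level sets has flat
length at most $m_0\|v\|_{gx}\leqslant e^{-t}\ell$, where
$\ell=m_0|z_x(v)|/\sqrt a$. This level set is not null-homologous.
Tightening it, we find a saddle connection of $x$ with horizontal
component at most $\ell$ and vertical component at most $e^{-2t}\ell$.
Letting $t\to\infty$, we see that $x$ has a saddle connection parallel
to $z_x(v)$ of length at most $\ell$.

By \eqref{eq:generic}, the direction of $z_x(v)$ determines $\pm v$. The
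number of saddle connections of bounded length is $\nu$-integrable
\cite{Ve,EMa}. So the expected number of periods of $\cW$ in a set
defines a locally finite $G$-invariant measure on $\R^2\setminus\{0\}$,
which must be a multiple of Lebesgue measure. Finally, by
\eqref{eq:core}, each cylinder of area greater than $a$ gives an element
of $\cV_x$.
\end{proof}

\section{Strategy for the proof of Theorem~\ref{thm:main}}
\label{sec:strategy}

In view of Lemma~\ref{lem:easy}, it remains to exclude a sequence $X_i$
of fixed genus with $d(X_i)\to\infty$ and $\delta(X_i)$ bounded. Suppose
there is one. Passing to a subsequence, we may assume that
$\delta(X_i)=K$ is constant, that the $X_i$ lie in one stratum, and that
the conclusion of Theorem~\ref{thm:emm} holds.

\begin{Lemma}
The manifold $\cN$ has rank at least two.
\end{Lemma}

\begin{proof}
If $r=1$ then $E=P$. For a square-tiled surface of degree $d$ in $\cN$,
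the period map identifies $\Lambda$ with $\Z^2$, and the two vectors of
a basis of $\Lambda$ have intersection number $\pm1/d$. Since $\Lambda$
is flat, $d$ is the same for all the $X_i$.
\end{proof}

The proof has three steps.

\noindent\textbullet\ In \S\ref{sec:isogeny} we consider any invariant
coupling of $\nu$ with itself. If the two surfaces have a period in
common, then the Hodge structures $E$ are isogenous.

\noindent\textbullet\ In \S\ref{sec:bound} we bound the denominator of
this isogeny in terms of $\cN$ alone. This is the step which would fail
in rank one.

\noindent\textbullet\ In \S\ref{sec:good} we apply this to the pairs
$(X_i,hX_i)$, and call $h$ \emph{good} if the isogeny exists. In
\S\ref{sec:descent} we fix a prime $p$ and show, by removing one factor
$p$ from the level at a time, that some matrix with denominator $p$ is
good. This contradicts the bound.

\section{A common period gives an isogeny}\label{sec:isogeny}

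In this section and the next, $(\Omega,\lambda)$ is an extension of
$\cN$ in two ways, through maps $x$ and $y$. We are given an equivariant
field of \emph{nonzero} subgroups
\[
\cR\subset\{(v,v')\in\Lambda_x\oplus\Lambda_y:\ z_x(v)=z_y(v')\}.
\]

\begin{Proposition}\label{prn:isogeny}
Almost everywhere, $\cR\otimes\R$ is the graph of a rational symplectic
isomorphism $A:E_x\to E_y$ with $z_yA=z_x$, and $A$ is an isometry for
the Hodge norms.
\end{Proposition}

\begin{proof}
Since $z_x$ and $z_y$ are injective on the lattices, $\cR$ meets each
summand trivially. So $\cR\otimes\R$ is the graph of an isomorphism
between two nonzero rational subspaces. By Lemma~\ref{lem:fields}, each
of them is $P$, $E^0$ or $E$, and by \eqref{eq:generic} it is $E$. This
defines $A$, which is flat along $G$-orbits.

Pull back the intersection form of $E_y$ by $A$. By
Lemma~\ref{lem:fields}, the result spans an $L$-invariant line. So it is
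a multiple of the intersection form on $P_x$ plus a multiple of the
intersection form on $E^0_x$. The two multiples are equal, since
otherwise $P_x$ would be an eigenspace of a rational endomorphism,
contrary to \eqref{eq:generic}. Thus $A$ multiplies the form by a
scalar. It maps $E_x^0$ to $E^0_y$, hence $P_x$ to $P_y$. On these
planes the form is determined by the periods, as both surfaces have area
one. So the scalar is $1$.

To show that $A$ is an isometry, we compare two period maps on the disc
$\SO(2)\backslash G$. Let $F_1(g)\subset E_x\otimes\C$ be the $(1,0)$
part of the Hodge structure of $gx$. Let $F_2(g)$ be the image under
$A^{-1}$ of the $(1,0)$ part for $gy$. These are holomorphic maps from
the disc to the Siegel space of $E_x$. We regard the latter as a bounded
domain in an affine chart of the complex Lagrangian Grassmannian.

For almost every point of $\Omega$, almost every ray from the centre of
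the disc is Oseledets generic for both $x$ and $y$, and returns
infinitely often to a set on which $\|A\|$ is bounded. There are no zero
exponents, so the stable subspaces $E^s_x$ and $E^s_y$ of such a ray are
Lagrangian. The returns show that $AE^s_x=E^s_y$.

At time $t$ on the ray, choose a symplectic basis $e_j,f_j$ of $E_x$
which is orthonormal at time $0$ and orthogonal at time $t$, and in
which $e_j$ has norm $s_j\leqslant1$ at time $t$. With the appropriate
sign, $F_1$ is spanned by the vectors $e_j\pm\sqrt{-1}\,s_j^2f_j$. As
$t\to\infty$, each $s_j$ tends to $0$ and the span of the $e_j$ tends to
$E^s_x$. Thus $F_1$ tends to $E^s_x\otimes\C$. Likewise $F_2$ tends to
$A^{-1}E_y^s\otimes\C$, which is the same point.

Two bounded holomorphic maps on the disc with the same radial limits
almost everywhere are equal. Hence $A$ respects the Hodge structures.
Being symplectic, it is an isometry.
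\end{proof}

\begin{Remark}
The last part is a case of the theorem of the fixed part, which Filip
\cite{Fi1} proved for invariant measures on a single stratum.
\end{Remark}

\section{The denominator of the isogeny}\label{sec:bound}

\begin{Proposition}\label{prn:bound}
There is an integer $q\geqslant1$, depending only on $\cN$, such that
$qA\Lambda_x\subset\Lambda_y$ almost everywhere.
\end{Proposition}

The idea is to count the vectors of $\cV$ on both sides. Their number
grows like $T^2$, whereas the lattice has rank $2r>2$. We need the
following local estimate.

\begin{Lemma}\label{lem:local}
Let $\Lambda$ and $\Lambda'$ be $\Z_p$-lattices of the same volume in
$\Q_p^m$, with $m\geqslant4$. Let $Q$ be the least power of $p$ with
$Q\Lambda\subset\Lambda'$, and let $|\cdot|'$ be the $p$-adic norm with
unit ball $\Lambda'$. For a uniformly distributed primitive vector $w$
of $\Lambda$,
\[
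\mathbf E\bigl[(|w|')^{-2}\bigr]\leqslant\min(1,\,3Q^{-1/4}).
\]
\end{Lemma}

\begin{proof}
Computing the volume of $\Lambda'$ in polar coordinates gives
$\mathbf E[(|w|')^{-m}]=1$. By H\"older's inequality, the integral of
$(|w|')^{-2}$ over an event of probability $\beta$ is at most
$\beta^{1-2/m}\leqslant\beta^{1/2}$. Taking $\beta=1$ gives the first
bound.

If $Q>1$, then $Q$ times one of the coordinates in a basis of $\Lambda'$
is a surjective linear form $\varphi:\Lambda\to\Z_p$, and
$|w|'\geqslant Q|\varphi(w)|_p$. So the event $|w|'<Q^{1/2}$ has
probability at most $2Q^{-1/2}$. The expectation is therefore at most
$Q^{-1}+\sqrt2\,Q^{-1/4}\leqslant3Q^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prn:bound}]
Put $\Lambda'=A^{-1}\Lambda_y$. It has the same covolume as $\Lambda_x$,
since $A$ is symplectic. The least integer $n$ with
$n\Lambda_x\subset\Lambda'$ is a $G$-invariant function. Restricting to
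an invariant subset of positive measure, we may assume that it is
constant. Then $\Lambda'$ ranges over a finite set of lattices in $E_x$.

For a primitive $v\in\Lambda_x$, let $k(v)$ be the positive rational
number such that $k(v)v$ is primitive in $\Lambda'$. Since $A$ preserves
periods and Hodge norms along the whole $G$-orbit, the map
$v\mapsto k(v)Av$ is a bijection from $\cV_x$ to $\cV_y$. It multiplies
the period of $v$ by $k(v)$. Let $\cV^k$ be the set of $v\in\cV_x$ with
$k(v)=k$. By Lemma~\ref{lem:sv}, applied to $y$ and to each $\cV^k$,
\begin{equation}\label{eq:count}
c(\cV)=\sum_kk^{-2}c(\cV^k)
=\mathbf E\sum_{v\in\cV_x,\ |z_x(v)|\leqslant1}k(v)^{-2}.
\end{equation}

We estimate the right side conditionally on $x$. We have
$k(v)=\prod_p|v|'_p$, where $|\cdot|'_p$ has unit ball
$\Lambda'\otimes\Z_p$, and this formula extends $k$ to the primitive
vectors of $\Lambda_x\otimes\widehat\Z$. By Lemma~\ref{lem:covers}, the
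conditional law of $\Lambda'$ is $\cK$-invariant. So we may replace
$k(v)^{-2}$ by its average over the orbit $\cK v$. The finitely many
orbits are open. Hence this average is at most $C$ times the average
over all primitive vectors, where $C$ depends only on $\cN$.

The last average is a product over primes. By Lemma~\ref{lem:local}, it
is at most $3Q^{-1/4}$ for each prime power $Q$ exactly dividing $n$.
Thus \eqref{eq:count} gives
\[
c(\cV)\leqslant3CQ^{-1/4}c(\cV).
\]
As $0<c(\cV)<\infty$, we get $Q\leqslant(3C)^4$. Take for $q$ the least
common multiple of the positive integers up to $(3C)^4$.
\end{proof}

\section{Good matrices}\label{sec:good}

We return to the sequence of \S\ref{sec:strategy}.

\subsection{Choices and notation}

Call a cylinder on a surface of area one \textbf{short} if its area is
greater than $a$ and its circumference is less than $\sqrt a$. Its
height is then greater than $\sqrt a$. Hence distinct short cylinders
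are disjoint, and a surface has at most $2/a$ oriented ones. By
\eqref{eq:core}, the core $c$ of a short cylinder satisfies
$\|\pi c\|<1$. By the choice of $a$ and the invariance of $\nu$, short
cylinders exist on a set of positive measure.

\paragraph{Choice.}
Fix a prime $p$ not dividing $q$. Take it so large that $\cK$ is
transitive on the primitive vectors of $\Lambda/p^2\Lambda$, and that a
set of positive $\nu$-measure of surfaces have a short cylinder with
$\pi c\notin p\Lambda$.

\paragraph{Notation.}
We drop the index $i$ when possible. Let $d$ be the degree of $X$, and
let $N$ be such that $\Gamma(N)\subset\hG$. Put
\[
\cX=\hG X,\qquad\Gamma'=\Gamma(p^2N),\qquad
\Delta=\{h\in\SL(2,\Q):ph\text{ is integral}\}.
\]
The set $\cX$ consists of $K$ square-tiled surfaces, each with period
lattice $\Z^2$. For $h\in\Delta$ we have
$h^{-1}\Gamma'h\subset\Gamma(N)$. Thus the sets $g\cX$ and $gh\cX$
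depend only on the class of $g$ in $G/\Gamma'$. We give this quotient
its invariant probability measure.

\medskip

Say that $x\in\cN$ is \textbf{linked} to $y\in\cN$ if there is a linear
map $A:E_x\to E_y$ with
\[
\|A\|\leqslant2,\qquad qA\Lambda_x\subset\Lambda_y,\qquad z_yA=z_x .
\]
For $h\in\Delta$, choose $g\in G/\Gamma'$ at random, and then $x\in g\cX$
at random. Let $e(h)$ be the probability that $x$ is linked to no
surface of $gh\cX$. We say that $h$ is \textbf{good} if $e(h)<1/(2K)$.

The elements of $\hG$ are good, and $e(h)$ depends only on $h\hG$. The
period lattices of $x$ and of the surfaces of $gh\cX$ are
$g\Z^2/\sqrt d$ and $gh\Z^2/\sqrt d$. So a link implies
$q\Z^2\subset h\Z^2$. Since $p$ does not divide $q$,
\begin{equation}\label{eq:integral}
\text{every good matrix belongs to }\SL(2,\Z).
\end{equation}

We also need a quantity which can be computed from the cusps. Let $u$ be
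one of the vectors $(1,0)$, $(0,1)$, $(1,1)$. The cylinders of $x=gX'$,
where $X'\in\cX$, are those of $X'$. Say that an oriented cylinder has
\textbf{type $u$} if its period on $X'$, which lies in $\Z^2$, is
congruent modulo $p^2$ to a unit times $u$. Let $S_u(h)$ be the expected
number of short cylinders $c$ of type $u$ on $x$ for which \emph{no}
surface $y\in gh\cX$ carries a vector $v'\in\Lambda_y$ with
\begin{equation}\label{eq:partner}
\|v'\|_y\leqslant2q,\qquad z_y(v')=q\,z_x(c).
\end{equation}
If $x$ is linked to $y$, then $v'=qA\pi c$ satisfies \eqref{eq:partner}.
Hence
\begin{equation}\label{eq:Se}
S_u(h)\leqslant(2/a)\,e(h).
\end{equation}

\subsection{Passing to the limit}

\begin{Proposition}\label{prn:good}
The following hold.
\begin{enumerate}
\item The supremum of $e(h)$ over the good matrices $h$ tends to $0$ as
$i\to\infty$.
\item For large $i$, the good matrices form a subgroup of $\SL(2,\Z)$.
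\item Let $\eta_i\to0$. For large $i$, every $h\in\Delta$ such that
$S_u(h)\leqslant\eta_i$ for some $u$ is good.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $h_i\in\Delta$ be any sequence. We construct a limit of the pairs
$(g\cX,gh_i\cX)$ which remembers the exact relations between periods.

Let $\Omega$ be the space of the following data:

\noindent\textbullet\ points $x_1,\dots,x_K,y_1,\dots,y_K$ of $\cN$;

\noindent\textbullet\ surjective homomorphisms
$\zeta_j:\Lambda_{x_j}\to(\Z/p^2\Z)^2$;

\noindent\textbullet\ saturated subgroups
$\cR_{jk}\subset\Lambda_{x_j}\oplus\Lambda_{y_k}$ on which
$z_{x_j}(v)=z_{y_k}(v')$.

\noindent
Subgroups are given the topology of pointwise convergence of their
indicator functions, in flat local trivialisations. The projection
$\Omega\to\cN^{2K}$ is proper, and $G$ acts continuously on $\Omega$.

Define an invariant probability measure $\lambda_i$ on $\Omega$ as
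follows. Choose $g\in G/\Gamma'$ at random, and list $g\cX$ and
$gh_i\cX$ in random orders. If $x_j=gX'$, let $\zeta_j$ be the period
map of $X'$ modulo $p^2$. Let $\cR_{jk}$ be the group of \emph{all}
pairs with equal periods. Each $x_j$ and each $y_k$ has law $\nu_i$. So,
along a subsequence, $\lambda_i$ converges to an invariant probability
measure $\lambda$, under which each $x_j$ and each $y_k$ has law $\nu$.

Let $f$ be a continuous compactly supported function on $\Omega$ which
is unchanged by renumbering the $x_j$ or the $y_k$. It pulls back to a
function on $G/\Gamma'$. By Theorem~\ref{thm:selberg},
\[
\Bigl\|\mu*f-\int f\Bigr\|_2\leqslant\theta\Bigl\|f-\int f\Bigr\|_2
\]
for each $\lambda_i$, and hence for $\lambda$. Therefore every symmetric
$G$-invariant function on $(\Omega,\lambda)$ is constant. Let $\cB_j$ be
the invariant set where $\cR_{jk}=0$ for all $k$, and put $\cB=\cB_1$.
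The number of $j$ such that a point lies in $\cB_j$ is symmetric and
invariant, and the $\cB_j$ have equal measure. So
\begin{equation}\label{eq:gap}
\lambda(\cB)\in\tfrac1K\Z .
\end{equation}

We claim that
\begin{equation}\label{eq:limit}
e(h_i)\longrightarrow\lambda(\cB).
\end{equation}
Apply Propositions~\ref{prn:isogeny} and~\ref{prn:bound} on each
invariant set $\{\cR_{1k}\neq0\}$ of positive measure. At almost every
point outside $\cB$, some $\cR_{1k}$ contains the pairs $(qv,qAv)$ for
all $v\in\Lambda_{x_1}$, where $A$ is a linear map with $\|A\|<2$. This
condition can be tested on a basis, so it is open. It implies that $x_1$
is linked to $y_k$. Hence $\limsup e(h_i)\leqslant\lambda(\cB)$.

Conversely, let $\cC_D$ be the set where some $\cR_{1k}$ contains a
nonzero pair of vectors of norm at most $D$. It is closed and disjoint
from $\cB$, so
\begin{equation}\label{eq:closed}
\limsup\lambda_i(\cC_D)\leqslant1-\lambda(\cB).
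\end{equation}
By Minkowski's theorem, every $\Lambda_x$ has a nonzero vector of norm
at most a constant $D_0$. So a link from $x_1$ to some $y_k$ puts the
point in $\cC_{2qD_0}$, for the measure $\lambda_i$. This proves
\eqref{eq:limit}.

We can now prove the three assertions. In each case it is enough to
consider sequences, and we may pass to subsequences.

(1) This follows from \eqref{eq:gap} and \eqref{eq:limit}.

(2) Let $h_i=h_i'h_i''$ with $h_i'$ and $h_i''$ good. Both factors are
in $\SL(2,\Z)$ by \eqref{eq:integral}, so they normalise $\Gamma'$. With
probability at least $1-e(h_i')-Ke(h_i'')$, the surface $x_1$ is linked
to a surface of $gh_i'\cX$, which is in turn linked to a surface of
$gh_i\cX$. Composing the two links and using (1), we get
$\lambda_i(\cC_{4q^2D_0})\to1$. By \eqref{eq:closed}, $\lambda(\cB)=0$,
so $h_i$ is good for large $i$. Thus for large $i$ the good matrices are
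closed under products. They form a union of cosets of $\Gamma(N)$, hence
a subgroup.

(3) Suppose that $S_u(h_i)\to0$ and $\lambda(\cB)>0$. Then $\cB$ is an
extension of $\cN$ through $x_1$. By Lemma~\ref{lem:covers}, on $\cB$
the conditional law of $\zeta_1$ given $x_1$ is $\cK$-invariant. By the
choice of $p$, on a subset of $\cB$ of positive measure the surface
$x_1$ has a short cylinder $c$ with $\zeta_1(\pi c)=u$. On $\cB$, no
$\cR_{1k}$ contains a pair $(q\pi c,v')$ with $\|v'\|\leqslant2q$. The
existence of a cylinder with all these properties is an open condition
on $\Omega$, and its $\lambda_i$-measure is at most $S_u(h_i)$. This
contradicts $S_u(h_i)\to0$. So $\lambda(\cB)=0$, and $h_i$ is good for
large $i$.
\end{proof}

\section{Lowering the level}\label{sec:descent}

\subsection{A formula in terms of cusps}

For a nonzero $w\in\Q^2$, let
\[
B_w=\{g\in G:\ |gw|<\sqrt{ad}\,\}.
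\]
Its quotient by the stabiliser of $w$ in $\hG$ is a cusp neighbourhood
of finite volume. Let $F(w)$ be the proportion of this volume formed by
the $g$ such that no surface $y\in g\cX$ carries a vector
$v'\in\Lambda_y$ of norm at most $2q$ and period $q\,gw/\sqrt d$. This
proportion does not change if the stabiliser is replaced by a subgroup
of finite index. Moreover,
\begin{equation}\label{eq:F}
F(\gamma w)=F(w)\qquad\text{for all }\gamma\in\hG .
\end{equation}

\begin{Lemma}\label{lem:unfold}
There are vectors $w\in\Z^2$, each congruent modulo $p^2$ to a unit
times $u$, and weights $\sigma_w\geqslant0$, such that
\[
S_u(h)=\sum_w\sigma_wF(h^{-1}w)\qquad\text{for all }h\in\Delta .
\]
\end{Lemma}

\begin{proof}
Consider the periods $w$ of the cylinders of type $u$ and of area
greater than $ad$ on the surfaces of $\cX$. Counted with multiplicity,
they form a $\Gamma'$-invariant set. A cylinder with period $w$ becomes
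short under $g$ exactly when $g\in B_w$. Unfolding the integral that
defines $S_u(h)$ gives a sum over the $\Gamma'$-orbits of these vectors.
The term of $w$ is, up to a factor independent of $h$, the volume of the
set of $g\in B_w/\Gamma'_w$ for which \eqref{eq:partner} has no
solution. Here $\Gamma'_w$ is the stabiliser of $w$ in $\Gamma'$.

The map $g\mapsto gh$ preserves Haar measure and takes $B_w$ to
$B_{h^{-1}w}$. Since $gw=(gh)(h^{-1}w)$, it turns the condition on $g$
into the one which defines $F(h^{-1}w)$. So this volume is $F(h^{-1}w)$
times the volume of $B_w/\Gamma'_w$.
\end{proof}

\subsection{Transvections}

\paragraph{Notation.}
Write $N=p^\kappa N'$ with $N'$ prime to $p$. For
$0\leqslant k\leqslant\kappa$, put $\Gamma_k=\Gamma(p^kN')$, so that
$\Gamma_\kappa=\Gamma(N)$. For $w\in\Z^2$, let $M_w$ be the nilpotent
matrix $\xi\mapsto\det(w,\xi)\,w$. Put
\[
t_{u,k}=I+p^{k-1}N'M_u\in\Delta .
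\]

For $k\geqslant1$, the three matrices $t_{u,k}$ lie in $\Gamma_{k-1}$
and generate $\Gamma_{k-1}/\Gamma_k$. Indeed, this quotient is
$\SL(2,\Z/p\Z)$ if $k=1$. If $k\geqslant2$ it is the additive group of
matrices of trace zero modulo $p$, which is spanned by the three
matrices $M_u$. For $k=0$, the matrix $t_{u,0}$ is not integral.

The following identity is the point where the congruence subgroup
$\Gamma(N)$ is compared with the cusps. The function $S_u$ is invariant
under right multiplication by $\Gamma_\kappa$, so the sums make sense.

\begin{Lemma}\label{lem:average}
For $0\leqslant k\leqslant\kappa$,
\[
\sum_{\gamma\in\Gamma_k/\Gamma_\kappa}S_u(t_{u,k}\gamma)
=\sum_{\gamma\in\Gamma_k/\Gamma_\kappa}S_u(\gamma).
\]
\end{Lemma}

\begin{proof}
Put $s=p^{k-1}N'$ and $t=t_{u,k}$. Let $w\equiv\beta u$ modulo $p^2$,
with $\beta$ a unit, and choose an integer $\alpha$ with
$\alpha\beta^2\equiv1$ modulo $p^2$. The matrix $n=I+\alpha sM_w$ fixes
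$w$, and
\[
n^{-1}t=I+s(M_u-\alpha M_w)-\alpha s^2M_wM_u .
\]
Both $M_u-\alpha M_w$ and $M_wM_u$ are divisible by $p^2$. Since $sp^2$
and $s^2p^2$ are integer multiples of $p^kN'$, the matrix
$\gamma_w=n^{-1}t$ lies in $\Gamma_k$. Therefore
\[
F\bigl((t\gamma)^{-1}w\bigr)=F\bigl((\gamma_w\gamma)^{-1}w\bigr).
\]
By \eqref{eq:F}, the right side depends only on the class of
$\gamma_w\gamma$ in $\Gamma_k/\Gamma_\kappa$. Sum over $\gamma$, then
over $w$ using Lemma~\ref{lem:unfold}.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:main}}

Let $\eta_i$ be $2/a$ times the supremum of $e$ over the good matrices.
By Proposition~\ref{prn:good}(1), $\eta_i\to0$. Fix $i$ so large that
assertions (2) and (3) of that proposition hold. This choice does not
depend on $k$, so no error accumulates in the induction below.

Suppose that every element of $\Gamma_k$ is good. By \eqref{eq:Se}, we
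have $S_u\leqslant\eta_i$ on $\Gamma_k$. By Lemma~\ref{lem:average}, for
each $u$ there is a $\gamma\in\Gamma_k$ with
$S_u(t_{u,k}\gamma)\leqslant\eta_i$. By Proposition~\ref{prn:good}(3),
$t_{u,k}\gamma$ is good. The good matrices form a group, so $t_{u,k}$ is
good.

Every element of $\Gamma_\kappa\subset\hG$ is good. For $k\geqslant1$,
the matrices $t_{u,k}$ and the group $\Gamma_k$ generate $\Gamma_{k-1}$.
By descending induction, every element of $\Gamma_0$ is good. Applying
the previous paragraph once more, with $k=0$, we find that $t_{u,0}$ is
good. This matrix is not integral, which contradicts
\eqref{eq:integral}.

Hence no sequence as in \S\ref{sec:strategy} exists, and
Theorem~\ref{thm:main} is proved.\qed

\end{document}
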